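# Coarse median spaces of finite rank: Assouad–Nagata dimension and injective metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quasigeodesic coarse median space of finite rank and bounded geometry has finite asymptotic Assouad–Nagata dimension. This settles, with linear control, a conjecture of Arzhantseva, Niblo, Wright and Zhang. We also prove that every quasigeodesic coarse median space of finite rank is equivariantly quasi-isometric to an injective metric space. Both proofs use coordinates obtained from gate retractions onto chain intervals.

## 1. Introduction

Write med for the operation of a median algebra. Its *rank* is the supremum of the k for which {0,1}ᵏ embeds in it. Following Bowditch [Bo1], a map μ: X³ → X on a metric space (X,d) is a *coarse median of rank at most n* if there are K and H: ℕ → [0,∞) with the following properties.

* d(μ(a,b,c), μ(a′,b′,c′)) ≤ K(d(a,a′)+d(b,b′)+d(c,c′)) + H(0) for all points.
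* For every A ⊂ X with 1 ≤ |A| ≤ k there are a finite median algebra Π of rank at most n and maps π: A → Π and ι: Π → X such that ιπ moves points by at most H(k), and ι preserves medians up to error H(k).

We call X *quasigeodesic* if it is quasi-isometric to a geodesic space. Such a space has *bounded geometry* if it is quasi-isometric to a connected graph of bounded degree.

An *r-chain* is a finite sequence of points with consecutive distances at most r. An *(r,R)-colouring* is a colouring in which every monochromatic r-chain has diameter at most R. The space X has *asymptotic dimension* less than N if for every r it has an (r,R)-colouring with N colours, for some R. If one can take R = Cr for all large r, its *asymptotic Assouad–Nagata dimension* is less than N.

### Previous results

Špakula and Wright [SW] proved Property A for geodesic coarse median spaces of finite rank and at most exponential volume growth. Under the same hypotheses, Arzhantseva, Niblo, Wright and Zhang proved subexponential asymptotic dimension growth [ANWZ, Theorem 1.2]. To my knowledge this is the best general bound so far. They conjectured that geodesic coarse median spaces of finite rank have finite asymptotic dimension [ANWZ, Conjecture 1.3].

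The printed conjecture omits a local finiteness hypothesis, but one is needed: infinite-dimensional real hyperbolic space has rank one and infinite asymptotic dimension.

Finite asymptotic dimension is known for finite-dimensional CAT(0) cube complexes [Wr], mapping class groups [BBF], and uniformly proper hierarchically hyperbolic spaces [BHS1]. Finite Assouad–Nagata dimension is known for mapping class groups [Hu] and, under local finiteness hypotheses, for *colourable* hierarchically hyperbolic spaces [DMS, Proposition 6.2]. Durham, Minsky and Sisto ask whether colourability can be dropped [DMS, Question 6.3].

Haettel, Hoda and Petyt [HHP] showed that hierarchically hyperbolic spaces are equivariantly quasi-isometric to injective spaces. Petyt and Zalloum [PZ] extended this to *strong* coarse median spaces, where the entire hull of each finite set is assumed to have a cubical model.

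### New results

Consider the following quasi-isometry invariant condition.

**(F)** For every r there are a uniformly bounded cover of X and a number V(r) such that each set of diameter at most r meets at most V(r) members of the cover.

Bounded geometry implies (F), and (F) is necessary for finite asymptotic dimension.

**Theorem A.** *A quasigeodesic coarse median space of finite rank has finite asymptotic Assouad–Nagata dimension if and only if it satisfies (F). In particular, this holds if it has bounded geometry.*

Hierarchically hyperbolic spaces are coarse median of finite rank [BHS2, Theorem 7.3]. So Theorem A also answers the question of [DMS] for spaces of bounded geometry, including all hierarchically hyperbolic groups.

**Theorem B.** *Let (X,d,μ) be a quasigeodesic coarse median space of finite rank. Let G act isometrically on X, with d(gμ(x,y,z), μ(gx,gy,gz)) bounded uniformly in g,x,y,z. Then X is G-equivariantly quasi-isometric to an injective metric space with an isometric G-action.*

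**Corollary C.** *Let G be a finitely generated group with a coarse median of finite rank. Then G has finite Assouad–Nagata dimension and Hilbert space compression 1. If the median is coarsely equivariant as in Theorem B, then G is semihyperbolic, has solvable conjugacy problem, and has finitely many conjugacy classes of finite subgroups.*

The compression statement follows from Theorem A and [Ga]. The last three properties are known consequences of a proper cobounded action on an injective space; see [La, HHP].

### Method

Megrelishvili [Me] builds an intrinsic uniformity on a median algebra from the gate retractions onto its *chain intervals*, that is, its linearly ordered intervals. Using a lemma of Bowditch [Bo2], he shows that these maps separate points in finite rank.

We apply this in asymptotic cones and pull the retractions back to real-valued coordinates on X. This replaces the assumption of cubical models for intervals, which [HHP] used to control a metric σ inspired by [Bo3]. Theorem B follows in Section 3.

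In Section 4 we use these coordinates to collapse a ball of radius λs at scale s, with an error depending on λ but not on s. The induction on rank there is modelled on the cubical argument of [ANWZ]. In Section 5, injectivity removes the dependence on λ, and a descending induction on scales passes from balls to all of X.

## 2. Preliminaries

Fix X, μ and G as in Theorem B; for Theorem A take G trivial. Let n ≥ 2 bound the rank. Joining points at distance at most T, for large T, gives a G-invariant graph metric quasi-isometric to d. So we assume that **d is a graph metric on X**. Then μ is Lipschitz.

Constants in O(1) depend only on these fixed data. Subscripts record any further dependence.

We use three known results.

**(I) Cones** ([Bo1, Theorem 2.3]; [Ze, §3 and Proposition 5.1]). Every asymptotic cone (X_ω,d_ω) of X is, with the limit of μ, a median algebra of rank at most n. It carries a metric ρ, bi-Lipschitz equivalent to d_ω, such that ρ(a,c) = ρ(a,b)+ρ(b,c) whenever med(a,b,c) = b.

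**(II) Chain intervals** ([Me, Theorems 5.2 and 5.3], based on [Bo2, Lemma 2.4]). For distinct points x,y of a median algebra of finite rank there is a chain interval [u,v], with u ≠ v, such that med(u,v,x) = u and med(u,v,y) = v.

**(III) Injective hulls** ([La]; [HHP, Proposition 1.1]). A metric space E is *injective* if every 1-Lipschitz map to E from a subset of a metric space has a 1-Lipschitz extension to the whole space. Every metric space Y embeds isometrically in an injective hull, to which isometric actions extend. Suppose there is C such that every family of balls B(yᵢ,rᵢ) in Y with d(yᵢ,yⱼ) ≤ rᵢ+rⱼ has a common point after all radii are increased by C. Then Y is coarsely dense in its injective hull.

The coarse median axioms give a *transfer principle*. Fix a finite list of identities between median terms. Suppose that, for every assignment of the variables in a median algebra of rank at most n, one of the identities holds. Then the same is true in X, up to an error depending only on the list.

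Given a basepoint o, put a∧b = μ(o,a,b). A *meet* is an iterated expression a₁∧⋯∧a_k, bracketed from the left, with repetitions allowed. In a median algebra, ∧ is a semilattice operation. The next lemma is standard.

**Lemma 2.1.** *A meet of k points of X is within O_k(1) of a meet of n of them.*

*Proof.* By transfer, it suffices to show that in a median algebra of rank at most n some term of q = a₀∧⋯∧aₙ can be omitted. Let qᵢ be the meet omitting aᵢ, and suppose qᵢ ≠ q for all i. Choose a halfspace Uᵢ containing qᵢ but not q. Since q ∈ [o,qᵢ], we have o ∉ Uᵢ.

A halfspace missing o contains a meet exactly when it contains all its terms. Thus a_l ∈ Uᵢ exactly when l ≠ i. As n ≥ 2, the points o,a₀,…,aₙ show that these n+1 halfspaces pairwise cross. This forces rank at least n+1 [Bo1, §6]. ∎

**Lemma 2.2.** *Given C and numbers ε₀,ε₁,…, there is w₀ with the following property. If an infinite sequence (qⱼ) in X satisfies*

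$$d(q_0,q_j)\le Cw+\varepsilon_j,\qquad d(q_j,q_{j+1})\ge w-\varepsilon_j,\qquad d\big(q_j,\mu(q_0,q_j,q_{j+1})\big)\le\varepsilon_j$$

*for all j, then w ≤ w₀.*

*Proof.* Otherwise take examples with w → ∞, and form the cone with basepoints q₀ and scales w. The limit sequence is bounded and satisfies d_ω(qⱼ,qⱼ₊₁) ≥ 1 and qⱼ ∈ [q₀,qⱼ₊₁]. By (I), ρ(q₀,qⱼ) = Σ_{l<j} ρ(q_l,q_{l+1}) tends to infinity, a contradiction. ∎

## 3. Rulers and the proof of Theorem B

Put μ_g(x,y,z) = gμ(g⁻¹x,g⁻¹y,g⁻¹z). A *ruler* is a 1-Lipschitz function Φ: X → ℝ such that

$$|\Phi(\mu_g(x,y,z))-\operatorname{med}(\Phi x,\Phi y,\Phi z)|\le1\qquad\text{for all }g,x,y,z.$$

This is a variant of the contractions of [HHP]. Rulers are closed under negation, adding constants, and precomposition with elements of G. Define

$$\sigma(x,y)=\sup_\Phi|\Phi(x)-\Phi(y)|.$$

Indicator functions of points are rulers. So σ is a G-invariant metric, and 1 ≤ σ ≤ d on pairs of distinct points. From now on, **balls B(x,t), which are closed, diameters, and the Hausdorff distance Hd refer to σ**.

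### Rulers from chain intervals

**Lemma 3.1.** *If d(xᵢ,yᵢ) → ∞, then σ(xᵢ,yᵢ) → ∞.*

*Proof.* Suppose dᵢ = d(xᵢ,yᵢ) → ∞ while σ(xᵢ,yᵢ) ≤ S. In the cone with basepoints xᵢ and scales dᵢ, the limit points x and y are distinct. Choose a chain interval [u,v] as in (II).

The function ψ = ρ(u,·) embeds ([u,v],ρ) isometrically in a bounded real interval and preserves medians. Let Λ be a Lipschitz constant for ψ with respect to d_ω. Fix η > 0 and a finite set {zᵏ} that is (η/Λ)-dense in ([u,v],d_ω). Choose representatives uᵢ, vᵢ, zᵢᵏ, and put

$$\varphi_i(a)=\mu(u_i,v_i,a),\qquad f_i(a)=\min_k\Big(\psi(z^k)+\frac{\Lambda}{d_i}\,d(\varphi_i(a),z_i^k)\Big).$$

The Lipschitz constant of fᵢ tends to zero.

Let (aᵢ) be *any* sequence in X. Then φᵢ(aᵢ) is within O(dᵢ) of uᵢ, and by transfer it is within O(1) of φᵢφᵢ(aᵢ). It therefore has a limit ā ∈ [u,v], and

$$\psi(\bar a)\le\lim_\omega f_i(a_i)\le\psi(\bar a)+2\eta.\tag{1}$$

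In a median algebra the map med(u,v,·) is a homomorphism. Hence φᵢ(μ_g(a,b,c)) is within O(1) of μ(φᵢa,φᵢb,φᵢc). By (1), along any sequence of quadruples (g,a,b,c), the quantity

$$|f_i(\mu_g(a,b,c))-\operatorname{med}(f_ia,f_ib,f_ic)|$$

has ultralimit at most 2η. Its supremum over all quadruples is therefore at most 3η for ω-almost every i.

So fᵢ/(3η) is a ruler for ω-almost every i. Applying (1) to (xᵢ) and (yᵢ) gives S ≥ (ρ(u,v)−2η)/(3η). This is false for small η. ∎

### Gates

For t ∈ ℝ and nonempty S ⊂ ℝ, put pr(t;S) = med(t, inf S, sup S). This is the projection of t to the closed convex hull of S. For meets based at o, induction gives

$$\big|\Phi(a_1\wedge\dots\wedge a_k)-\operatorname{pr}(\Phi(o);\{\Phi(a_1),\dots,\Phi(a_k)\})\big|\le k-1.\tag{2}$$

The next lemma removes the dependence on k.

**Lemma 3.2.** *There is δ such that, for every o ∈ X and every nonempty A ⊂ X, some point γ_A(o) ∈ X satisfies*

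$$\big|\Phi(\gamma_A(o))-\operatorname{pr}(\Phi(o);\Phi(A))\big|\le\delta\qquad\text{for all rulers }\Phi.$$

*Proof.* Take meets based at o, and put W(q) = sup_{a∈A} d(q,q∧a). This function is finite, integer-valued and uniformly Lipschitz. Among meets of n elements of A, choose p = a₁∧⋯∧aₙ minimising W, and put w = W(p).

Let q₀ = p and qⱼ₊₁ = qⱼ∧bⱼ, where bⱼ ∈ A attains W(qⱼ). We check the hypotheses of Lemma 2.2.

* By Lemma 2.1, qⱼ is within Oⱼ(1) of a meet of n elements of A. Thus d(qⱼ,qⱼ₊₁) = W(qⱼ) ≥ w−Oⱼ(1).
* For j ≥ 1, the point qⱼ is within Oⱼ(1) of the meet of the points p∧b_l with l < j, and hence of a meet of n of them. Each is within d-distance w of p. So d(q₀,qⱼ) ≤ Cw+Oⱼ(1), with C independent of j.
* By transfer, μ(q₀,qⱼ,qⱼ₊₁) is within Oⱼ(1) of qⱼ.

Hence w ≤ w₀, with w₀ independent of o and A.

Let T = {Φ(a₁),…,Φ(aₙ)}. By (2), adjoining any one element of Φ(A) to T changes pr(Φ(o);T) by at most w₀+2n. On the real line, pr(Φ(o);Φ(A)) is a limit of projections obtained by adjoining one element. So δ = w₀+3n works. ∎

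We call γ_A(o) a *gate* and fix one for each pair (A,o). The defining inequality gives the following.

* **(G1)** σ(γ_A(o), γ_{A′}(o′)) ≤ max{σ(o,o′), Hd(A,A′)} + 2δ.
* **(G2)** σ(o,γ_A(o)) ≤ σ(o,A)+δ.
* **(G3)** If a ∈ A, then Φ(γ_A(o)) is within δ of the interval with endpoints Φ(o) and Φ(a).
* **(G4)** γ_{B(x,t)}(o) ∈ B(x,t+δ).

**Lemma 3.3.** *There is Δ for which no points x,z₀,…,zₙ and rulers Φ₀,…,Φₙ satisfy*

$$\min\{\Phi_i(x),\Phi_i(z_i)\}>\Phi_i(z_l)+\Delta\qquad\text{for all }l\ne i.$$

*Proof.* Take meets based at x. By Lemma 2.1, the meet of all the z_l is within O(1) of a meet omitting some zᵢ. By (2), the value of Φᵢ on the first is at least min{Φᵢ(x),Φᵢ(zᵢ)}−n. Its value on the second is at most max_{l≠i} Φᵢ(z_l)+n. ∎

### The metric σ

**Lemma 3.4.** *Let Φ and Ψ be rulers, and let a,b be real numbers such that Φ(z) ≥ b−1 implies Ψ(z) ≥ a+1. Then Θ = min{Ψ,a}+max{Φ−b,0} is a ruler.*

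*Proof.* If Φ > b at either end of an edge, the first summand equals a at both ends. Otherwise the second summand vanishes at both ends. So Θ is 1-Lipschitz.

Note that Θ = Ψ wherever Ψ ≤ a. Let q = μ_g(x,y,z) and c = med(Θx,Θy,Θz).

Two of x,y,z satisfy Θ ≥ c. If c ≤ a, they satisfy Ψ ≥ c, so Ψ(q) ≥ c−1. If c > a, they satisfy Φ ≥ b+c−a, so Φ(q) ≥ b+c−a−1 and hence Ψ(q) > a. In both cases Θ(q) ≥ c−1.

Two of x,y,z satisfy Θ ≤ c. If c < a, they satisfy Ψ ≤ c, so Ψ(q) ≤ c+1 < a+1 and hence Φ(q) < b. If c ≥ a, they satisfy Φ ≤ b+c−a, so Φ(q) ≤ b+c−a+1. In both cases Θ(q) ≤ c+1. ∎

**Lemma 3.5.** *Put κ = 4δ+3. For all x,y ∈ X and t ≥ 0,*

$$\sigma(y,B(x,t))\le\max\{\sigma(x,y)-t,0\}+\kappa.\tag{3}$$

*Consequently σ and d are bi-Lipschitz equivalent, and*

$$\operatorname{Hd}(B(x,t),B(x',t'))\le\sigma(x,x')+|t-t'|+\kappa.\tag{4}$$

*Proof.* Let t ≥ δ, B = B(x,t) and z = γ_B(y). We claim that

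$$\sigma(z,y)\le\max\{\sigma(x,y)-t,0\}+3\delta+3.$$

By (G4), this gives (3) for radii at least 2δ. For smaller radii (3) is trivial.

Let Φ be a ruler with ℓ = Φ(y)−Φ(z) > 3δ+3, normalised so that sup_B Φ = 0. Since Φ(y) exceeds its projection to the hull of Φ(B), that projection is 0. Thus |Φ(z)| ≤ δ and Φ(y) ≥ ℓ−δ. In particular y lies in U = {Φ ≥ δ+1}.

The point v = γ_U(x) satisfies Φ(v) ≥ 1, so v ∉ B. Choose a ruler Ψ with Ψ(x) = 0 and Ψ(v) > t. Then pr(0;Ψ(U)) > t−δ ≥ 0, so Ψ > t−δ throughout U.

Apply Lemma 3.4 with a = t−δ−1 and b = δ+2. The resulting ruler has Θ(x) ≤ 0 and Θ(y) ≥ t+ℓ−3δ−3. Hence ℓ ≤ σ(x,y)−t+3δ+3, proving the claim.

Inequality (4) follows from (3). Also by (3), if σ(x,y) > κ+2, then some x′ ∈ B(x,κ+2) has σ(x′,y) ≤ σ(x,y)−1. So x and y are joined by at most σ(x,y)+1 steps of σ-length at most κ+2. By Lemma 3.1, these steps have uniformly bounded d-length. ∎

*Proof of Theorem B.* By Lemma 3.5, it suffices to verify the condition in (III) for σ. Suppose σ(xᵢ,xⱼ) ≤ rᵢ+rⱼ for all i,j. By (3), the balls Aᵢ = B(xᵢ,rᵢ+κ+1) pairwise intersect. Hence

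$$w=\inf_z\sup_i\sigma(z,A_i)$$

is finite, and we must bound it uniformly.

Choose q₀ with supᵢ σ(q₀,Aᵢ) < w+1. Given qⱼ, choose iⱼ with σ(qⱼ,A_{iⱼ}) > w−1, and let qⱼ₊₁ be the gate of qⱼ on A_{iⱼ}. By (G4) and (3),

$$\sigma(q_j,q_{j+1})\ge w-1-\delta-\kappa.$$

Fix a ruler Φ. The closed convex hulls Jᵢ of the sets Φ(Aᵢ) are pairwise intersecting compact intervals, so they have a common point. Replacing Φ by −Φ if necessary, assume that t₀ = Φ(q₀) is at most this point.

The successive projections tⱼ₊₁ = pr(tⱼ;J_{iⱼ}) then equal max{tⱼ, min J_{iⱼ}}. They form a nondecreasing sequence in [t₀,t₀+w+1], and |Φ(qⱼ)−tⱼ| ≤ jδ. Taking suprema over Φ gives

$$\sigma(q_0,q_j)\le w+O_j(1),\qquad\sigma\big(q_j,\mu(q_0,q_j,q_{j+1})\big)=O_j(1).$$

Since σ and d are bi-Lipschitz equivalent, Lemma 2.2 bounds w. ∎

## 4. Collapsing a ball

Put C₀ = 4(n+1)(2n+3) and N₀ = (2n+2)ⁿ⁺¹. It is essential below that these numbers do not depend on λ.

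**Proposition 4.1.** *For every λ ≥ 1 there is a positive integer w such that the following holds for all sufficiently large s. Every ball Z = B(o₀,λs) has a labelling of its points and a map c: Z → X such that:*

1. *σ(x,c(x)) ≤ C₀s for all x ∈ Z;*
2. *at most N₀ labels occur on any subset of diameter at most s;*
3. *if x and y have the same label and σ(x,y) ≤ s, then σ(c(x),c(y)) ≤ w.*

The proof repeatedly replaces a pair (o,x) by a pair (o′,x′) nested between o and x. The point x moves only a bounded multiple of s. The new basepoint o′ may move far, but it hardly depends on x. Finite rank forces the process to stop with the two points close together.

Throughout, L = 4s, and s is large in terms of λ and the fixed data.

### One step

The input is a pair (o,x) with σ(o,x) ≤ 2λs. Put k = ⌊σ(o,x)/L⌋. If k < 2n+2, the step receives the label "stop" and has no output.

Otherwise, for 0 ≤ j ≤ n+1, put tⱼ = (k−2n−2+j)L and θⱼ = jL. For a ruler Φ, write

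$$M_\Phi(t)=\sup_{B(o,t)}\Phi,\qquad m_\Phi(\theta)=\inf_{B(x,\theta)}\Phi.$$

The first function is nondecreasing and the second is nonincreasing. Put Δ₁ = Δ+4δ.

**Claim 1.** *There is j ∈ {0,…,n} such that every ruler Φ satisfies*

$$\min\{m_\Phi(\theta_j),M_\Phi(t_{j+1})\}\le\max\{m_\Phi(\theta_{j+1}),M_\Phi(t_j)\}+\Delta_1.\tag{5}$$

*Proof.* Suppose that for every j some Φⱼ violates (5). For 0 ≤ l ≤ n, put

$$z_l=\gamma_{B(o,t_{l+1})}\big(\gamma_{B(x,\theta_l)}(o)\big).$$

For Φ = Φⱼ we have Φ(o) ≤ M_Φ(tⱼ) < m_Φ(θⱼ) ≤ Φ(x). Hence Φ(z_l) is within 2δ of

$$\min\big\{\max\{\Phi(o),m_\Phi(\theta_l)\},\,M_\Phi(t_{l+1})\big\}.$$

For l = j this is the left side of (5), which is at most Φ(x). For l < j it is at most M_Φ(tⱼ). For l > j it is at most max{M_Φ(tⱼ), m_Φ(θⱼ₊₁)}. This contradicts Lemma 3.3. ∎

Choose the least such j, give the step the label (k,j), and write t = tⱼ and θ = θⱼ. Then

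$$t+\theta+2L\le\sigma(o,x)\le t+(2n+3)L.\tag{6}$$

For each ruler Φ, define

$$e(\Phi)=\max\Big\{0,\ \min\{-M_\Phi(t),\ M_\Phi(t+L),\ m_\Phi(\theta+2s)\}\Big\}.$$

If e(Φ) > 0, then U_Φ = {Φ ≥ 0} contains x, and we put

$$p_\Phi=\gamma_{B(o,\,2\lambda e(\Phi))}\big(\gamma_{U_\Phi}(o)\big).$$

The outer gate makes p_Φ approach o as e(Φ) approaches zero. Finally, set

$$P=\{o\}\cup\{p_\Phi:e(\Phi)>0\},\qquad p=\gamma_P(x),$$

$$o'=\gamma_{B(o,t)}(p),\qquad x'=\gamma_{B(o,t)}(x).$$

The output is (o′,x′). By (G2), (3) and (6),

$$\sigma(x,x')\le(2n+3)L+O(1).\tag{7}$$

Let Ψ be a ruler with Ψ(o) ≤ Ψ(x). By (G3), Ψ(P) lies within 2δ of [Ψ(o),Ψ(x)]. Also Ψ(x′) is within δ of min{Ψ(x),M_Ψ(t)}. Thus, up to errors O(1),

$$\Psi(p),\Psi(x')\in[\Psi(o),\Psi(x)],\qquad\Psi(o')=\min\{\Psi(p),\Psi(x')\}.\tag{8}$$

Moreover Ψ(p) = sup_P Ψ+O(1) and inf_P Ψ = Ψ(o)+O(1). Therefore

$$\Psi(p)=\sup_P\Psi+\inf_P\Psi-\Psi(o)+O(1).\tag{9}$$

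Formula (9) is invariant under Ψ ↦ −Ψ, so it holds for every ruler.

**Claim 2 (progress).** *Some ruler Φ satisfies*

$$\Phi(x),\Phi(p)\ge-3\delta,\qquad\Phi(o),\Phi(x')\le-2s+\delta.$$

*Proof.* Choose Φ with Φ(x)−Φ(o) ≥ σ(o,x)−1, normalised so that Φ(o) = −t−2s. Rulers are 1-Lipschitz for σ. Together with (6) and (3), this gives

$$M_\Phi(t)\le-2s,\qquad m_\Phi(\theta+2s)\ge4s-1,$$

$$M_\Phi(t+L)\ge\Phi(x)-\sigma(x,B(o,t+L))\ge2s-1-\kappa.$$

So e(Φ) ≥ 3s/2, and x ∈ U_Φ. By (G2), the point γ_{U_Φ}(o) is within 2λs+δ of o, so it lies in B(o,2λe(Φ)). It follows that Φ(p_Φ) ≥ −2δ, and then

$$\Phi(p)\ge\min\{\Phi(x),\sup_P\Phi\}-\delta\ge-3\delta.$$

Finally, Φ(x′) ≤ M_Φ(t)+δ. ∎

**Claim 3 (stability).** *Suppose that (o,x) and (õ,x̃) receive the same label (k,j), that σ(o,õ) ≤ u, and that σ(x,x̃) ≤ 2s. Then*

$$\sigma(o',\tilde o')=O_\lambda(u+1),\qquad\sigma(x',\tilde x')\le\sigma(x,\tilde x)+O(u+1).$$

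*Proof.* Tildes denote the data of the second pair. We first show that

$$|e(\Phi)-\tilde e(\Phi)|\le u+\kappa+\Delta_1\qquad\text{for every ruler }\Phi.\tag{10}$$

By symmetry, it suffices to bound ẽ(Φ) from below when e(Φ) > Δ₁. In that case M_Φ(t) < 0, and the left side of (5) is at least e(Φ). So (5) forces m_Φ(θ+L) ≥ e(Φ)−Δ₁. Since B(x̃,θ+2s) ⊂ B(x,θ+L), we obtain

$$\tilde m_\Phi(\theta+2s)\ge e(\Phi)-\Delta_1.$$

By (4), the functions M_Φ for the two pairs differ by at most u+κ. This proves (10).

If e(Φ) and ẽ(Φ) are both positive, then (G1), (4) and (10) give σ(p_Φ,p̃_Φ) = O_λ(u+1). If only e(Φ) is positive, then (G4) and (10) give σ(p_Φ,õ) = O_λ(u+1). The remaining case is symmetric. Hence Hd(P,P̃) = O_λ(u+1).

By (9), σ(p,p̃) = O_λ(u+1). Both assertions now follow from (G1) and (4). ∎

### Proof of Proposition 4.1

For x₀ ∈ Z, iterate the step from (o₀,x₀). Denote the successive pairs by (oᵢ,xᵢ), the auxiliary points by pᵢ, and the rulers of Claim 2 by Φᵢ. We consider at most n+1 steps, so errors O(1) accumulate to O(1).

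By (8), a ruler Ψ with Ψ(o₀) ≤ Ψ(x₀) satisfies, up to O(1),

$$\Psi(o_0)\le\Psi(o_1)\le\dots\le\Psi(o_i)\le\Psi(x_i)\le\dots\le\Psi(x_1)\le\Psi(x_0).\tag{11}$$

Formula (8) remains valid for Ψ at each step. Indeed, if Ψ(oᵢ) > Ψ(xᵢ), then these values differ by O(1), and (8) for −Ψ shows that all the values involved agree up to O(1). In particular, σ(oᵢ,xᵢ) ≤ λs+O(1) ≤ 2λs, so each pair is a valid input.

Suppose that none of the steps 0,…,n stops. Since Φᵢ(xᵢ)−Φᵢ(oᵢ) ≥ 2s−O(1), (11) forces Φᵢ(o₀) ≤ Φᵢ(x₀). The following therefore hold up to O(1).

* Both Φᵢ(x₀) and Φᵢ(pᵢ) are nonnegative.
* If l > i, then Φᵢ(p_l) ≤ Φᵢ(x_l) ≤ Φᵢ(xᵢ₊₁) ≤ −2s.
* If l < i, then min{Φᵢ(p_l), Φᵢ(x_{l+1})} = Φᵢ(o_{l+1}) ≤ Φᵢ(oᵢ) ≤ −2s. Since Φᵢ(x_{l+1}) ≥ Φᵢ(xᵢ) ≥ 0, this gives Φᵢ(p_l) ≤ −2s.

For large s, the points x₀,p₀,…,pₙ contradict Lemma 3.3. So the process stops at some i ≤ n.

Put c(x₀) = oᵢ, and label x₀ by its sequence of step labels. By (7) and the stopping rule,

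$$\sigma(x_0,c(x_0))\le n(2n+3)L+(2n+2)L+O(1)\le C_0s.$$

This is assertion 1.

Now let σ(x₀,x̃₀) ≤ s, and suppose that their first i steps have the same labels. Induction using Claim 3 gives

$$\sigma(o_i,\tilde o_i)=O_\lambda(1),\qquad\sigma(x_i,\tilde x_i)\le s+O_\lambda(1)\le2s.$$

This proves assertion 3. It also shows that σ(oᵢ,xᵢ) and σ(õᵢ,x̃ᵢ) differ by less than L. So on a set of diameter at most s, each initial sequence of labels allows at most two next values of k, and hence at most 2(n+1) next labels. This proves assertion 2. ∎

## 5. Proof of Theorem A

Assume (F). By Section 3, there is δ₁ such that every point of the injective hull E of (X,σ) is within δ₁ of a point of X. By (F), there is a map ν: X → X of bounded displacement which takes at most V values on each set of diameter at most 1+2δ₁. Put

$$N=N_0^2V,\qquad\beta=2N(4C_0+5).$$

These constants do not depend on λ. All colourings below use the same N colours and the metric σ.

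**Lemma 5.1.** *For every λ ≥ 1 and all sufficiently large s, every ball Z = B(o,λs) has a map h: Z → X which moves points by at most (2C₀+2)s and takes at most N values on each set of diameter at most s.*

*Proof.* Apply Proposition 4.1 to Z′ = B(o,(λ+C₀)s), obtaining w, a labelling, and c. Then c(Z) ⊂ Z′. Assume s ≥ 2w². We use injectivity to smooth c.

Form a graph on Z′ by joining points that have the same label and are within distance w. Let Y be a component, with path metric d_Y. If d_Y(y,y′) ≤ 2w, then σ(y,y′) ≤ s, and so σ(c(y),c(y′)) ≤ w. Subdividing paths gives

$$\sigma(c(y),c(y'))\le w\Big\lceil\frac{d_Y(y,y')}{2w}\Big\rceil\le d_Y(y,y')\qquad\text{whenever }d_Y(y,y')\ge2w.$$

Thus c is 1-Lipschitz on a maximal 2w-separated subset of (Y,d_Y). Extend this restriction to a 1-Lipschitz map Y → E, and move each value by at most δ₁ into X.

Doing this on every component gives a map c*: Z′ → X. It moves points by at most (C₀+1)s+2w+δ₁, and it sends adjacent vertices to points within 1+2δ₁ of each other.

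Put h = ν∘c*∘c. The displacement bound holds for large s. If S ⊂ Z has diameter at most s, then c(S) is a union of at most N₀ sets of diameter at most w. Each of these splits by label into at most N₀ cliques of the graph. On each clique, ν∘c* takes at most V values. Hence |h(S)| ≤ N. ∎

**Lemma 5.2.** *For every λ ≥ 1 there is r₀(λ) such that, for r ≥ r₀(λ), every set of diameter at most λr has an (r,βr)-colouring.*

*Proof.* Put s = 2Nr, and place the set in a ball Z of radius λs. With h as in Lemma 5.1, put

$$S_j(x)=h(Z\cap B(x,jr)),\qquad0\le j\le N.$$

These sets are nested and have between 1 and N elements. Colour x by the least j < N with Sⱼ(x) = Sⱼ₊₁(x).

If x and y have colour j and σ(x,y) ≤ r, then Sⱼ(y) ⊂ Sⱼ₊₁(x) = Sⱼ(x), and symmetrically. So Sⱼ is constant on each r-chain of colour j. All points of the chain are therefore within Nr+(2C₀+2)s of a single point. Its diameter is at most βr. ∎

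It remains to pass from bounded sets to X. We use the standard union argument, as in [BDLM], inside a descending induction on scales. A related passage from local to global dimension appears in [BL].

Put C = (7β)ᴺ. Fix a finite set Z ⊂ X and r ≥ r₀(C²).

**Claim.** *If Z has a (Cr,C²r)-colouring, then it has an (r,Cr)-colouring.*

*Proof.* Let Z₁,…,Z_N be the given colour classes. Each is a union of sets of diameter at most C²r that are more than Cr apart. Colouring these sets separately by Lemma 5.2 gives Z_k a (t,βt)-colouring for every t ∈ [r,Cr].

Put Y_k = Z₁∪⋯∪Z_k and R_k = (7β)ᵏr. We show by induction that Y_k has an (r,R_k)-colouring, starting with Y₀ = ∅. Keep the colouring of Y_{k−1}, and give Z_k a (t,βt)-colouring with t = 3R_{k−1} ≤ Cr.

Consider a monochromatic r-chain in Y_k. Each consecutive run in Y_{k−1} has diameter at most R_{k−1}. Since R_{k−1}+2r ≤ t, the points of the chain that lie in Z_k form a monochromatic t-chain. The whole chain therefore has diameter at most

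$$\beta t+2(R_{k-1}+r)\le7\beta R_{k-1}=R_k.$$

Taking k = N proves the claim. ∎

For large m, the constant colouring of Z is a (Cᵐr,Cᵐ⁺¹r)-colouring. Applying the claim at the scales Cᵐ⁻¹r,…,Cr,r gives an (r,Cr)-colouring of Z.

Any failure of a colouring of X to be an (r,Cr)-colouring is witnessed on a finite set. By compactness of {1,…,N}^X, the whole space has an (r,Cr)-colouring for every r ≥ r₀(C²). Since σ and d are bi-Lipschitz equivalent, X has asymptotic Assouad–Nagata dimension at most N−1.

Conversely, given an (r,R)-colouring with finitely many colours, the monochromatic r-components form a cover as in (F). ∎

## References

* **[ANWZ]** G. Arzhantseva, G. Niblo, N. Wright, J. Zhang, *A characterization for asymptotic dimension growth*, arXiv:1612.06638.
* **[BBF]** M. Bestvina, K. Bromberg, K. Fujiwara, *Constructing group actions on quasi-trees and applications to mapping class groups*, Publ. Math. IHÉS 122 (2015).
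* **[BDLM]** N. Brodskiy, J. Dydak, M. Levin, A. Mitra, *A Hurewicz theorem for the Assouad–Nagata dimension*, J. London Math. Soc. 77 (2008).
* **[BHS1]** J. Behrstock, M. Hagen, A. Sisto, *Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups*, Proc. London Math. Soc. 114 (2017).
* **[BHS2]** J. Behrstock, M. Hagen, A. Sisto, *Hierarchically hyperbolic spaces II*, arXiv:1509.00632.
* **[BL]** S. Buyalo, N. Lebedeva, *Dimensions of locally and asymptotically self-similar spaces*, St. Petersburg Math. J. 19 (2008).
* **[Bo1]** B. Bowditch, *Coarse median spaces and groups*, Pacific J. Math. 261 (2013), 53–93.
* **[Bo2]** B. Bowditch, *Embedding median algebras in products of trees*, Geom. Dedicata 170 (2014), 157–176.
* **[Bo3]** B. Bowditch, *Median and injective metric spaces*, Math. Proc. Cambridge Philos. Soc. 168 (2020).
* **[DMS]** M. Durham, Y. Minsky, A. Sisto, *Asymptotically CAT(0) metrics, Z-structures, and the Farrell–Jones Conjecture*, arXiv:2504.17048.
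* **[Ga]** Ś. Gal, *Asymptotic dimension and uniform embeddings*, Groups Geom. Dyn. 2 (2008).
* **[HHP]** T. Haettel, N. Hoda, H. Petyt, *Coarse injectivity, hierarchical hyperbolicity, and semihyperbolicity*, arXiv:2009.14053.
* **[Hu]** D. Hume, *Embedding mapping class groups into a finite product of trees*, Groups Geom. Dyn. 11 (2017).
* **[La]** U. Lang, *Injective hulls of certain discrete metric spaces and groups*, J. Topol. Anal. 5 (2013).
* **[Me]** M. Megrelishvili, *Intrinsic uniform structure on median algebras*, arXiv:2605.16096.
* **[PZ]** H. Petyt, A. Zalloum, *Constructing metric spaces from systems of walls*, with an appendix with D. Spriano, arXiv:2404.12057.
* **[SW]** J. Špakula, N. Wright, *Coarse medians and Property A*, arXiv:1602.06084.
* **[Wr]** N. Wright, *Finite asymptotic dimension for CAT(0) cube complexes*, Geom. Topol. 16 (2012).
* **[Ze]** R. Zeidler, *Coarse median structures and homomorphisms from Kazhdan groups*, arXiv:1408.1866.
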